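\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,mathrsfs,esint}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\M}{\mathbb M}
\newcommand{\X}{\mathbb X}
\newcommand{\Y}{\mathbb Y}
\newcommand{\G}{\mathbb G}
\newcommand{\R}{\mathbb R}
\newcommand{\Ho}{\mathcal H}
\newcommand{\V}{\mathcal V}
\newcommand{\ve}{\varepsilon}
\newcommand{\mm}{\mathfrak m}
\newcommand{\Hs}{\mathscr H}
\newcommand{\Ric}{\mathbf{Ric}}
\newcommand{\Tr}{\mathbf{Tr}}
\newcommand{\diam}{\operatorname{diam}}

\title{Sub-Riemannian Cheeger--Colding theory on totally geodesic Riemannian foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
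We describe the Gromov--Hausdorff limits of the sub-Riemannian manifolds defined by totally geodesic foliations, under the curvature bounds that give the generalized curvature dimension inequality. Almost every point of a limit has a unique tangent cone, which is a Carnot group of step at most two. The limit is rectifiable by sub-Riemannian manifolds, and the spectrum of the sub-Laplacian converges. For Sasakian manifolds with horizontal Ricci curvature bounded below, the Hausdorff measure converges as well, and the tangent cones are either almost everywhere the Heisenberg group of full dimension or almost everywhere Euclidean. As a corollary, Sasakian manifolds converging to a compact equiregular non-Riemannian limit cannot collapse, and are eventually diffeomorphic to it.
\end{abstract}

\tableofcontents

\section{Introduction}

In Riemannian geometry the Laplacian comparison theorem opens a long chain of results. It gives the Bishop--Gromov inequality, and hence Gromov's precompactness theorem. The theory of Cheeger and Colding \cite{Co,CC1,CC3} then describes the limits: they are rectifiable, their tangent cones are almost everywhere Euclidean, and volume and spectrum converge. In sub-Riemannian geometry the beginning of this chain has been built in two ways:
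\begin{itemize}
\item From Bochner type inequalities. The generalized curvature dimension inequality of Baudoin and Garofalo \cite{BG} implies volume doubling \cite{BBG} and Gromov--Hausdorff precompactness \cite{BBGM}.
\item From the variational theory of geodesics. This gives sub-Laplacian comparison theorems and measure contraction properties \cite{Ju,AL,LLZ,BGKT,BGMR}, and has led to a synthetic theory with its own compactness theorem \cite{BMR}.
\end{itemize}
To our knowledge, neither approach has produced a structure theorem for the limits, outside of locally homogeneous families such as the compact Heisenberg manifolds studied by Tashiro \cite{Ta}. The usual tools do not apply. Sub-Riemannian manifolds with smooth measures violate the Lott--Sturm--Villani condition \cite{RS}, and the Heisenberg group contains lines but does not split. The measure contraction property can fail for smooth structures of step two \cite{RZ}. Doubling and a Poincar\'e inequality alone allow non-integer dimensions \cite{EL}. Le Donne \cite{LD} proved that tangent cones of a doubling geodesic space are almost everywhere sub-Finsler Carnot groups if they are almost everywhere unique, but here uniqueness is the main thing to prove.

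\medskip

In this paper we prove a structure theory in the setting of Baudoin, Grong, Kuwada and Thalmaier \cite{BGKT}. We consider totally geodesic foliations $\M_j$ with horizontal rank $n$ and leaves of dimension $m$. We assume only the curvature conditions under which the generalized curvature dimension inequality is stated there. If the sub-Riemannian metric measure spaces $\M_j$ converge to $\X$, we show the following.
\begin{itemize}
\item At almost every point, $\X$ has a unique tangent cone. It is a sub-Riemannian Carnot group of step at most two, whose topological dimension does not depend on the point (Theorem \ref{tangent}).
\item Up to a null set, $\X$ is a countable union of almost isometric copies of subsets of $C^1$ sub-Riemannian manifolds (Theorem \ref{rect}).
\item The Hausdorff dimension of $\X$ is $n+2m$ if the sequence does not collapse, and at most $n+2m-1$ if it does (Theorem \ref{gap}).
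\item If $\X$ is compact, the eigenvalues of the sub-Laplacians converge to those of $\X$ (Theorem \ref{spectrum}).
\end{itemize}
For Sasakian manifolds the only assumption is a lower bound on the horizontal Ricci curvature. We then obtain the analogue of Colding's theorem, namely the convergence of Hausdorff measures
\[
\Hs^{n+2}_{\M_j}\longrightarrow \Hs^{n+2}_{\X},
\]
and a dichotomy with no Riemannian counterpart (Theorem \ref{sasaki}). Without collapse, almost every tangent cone is the Heisenberg group of dimension $n+1$. With collapse, almost every tangent cone is Euclidean. So a smaller Heisenberg group is never a limit, and convergence to a smooth non-Riemannian space forces topological stability (Corollary \ref{stability}).

\medskip

As in \cite{BGKT}, we work with the canonical variation $g_\ve$ of the metric. Its Ricci curvature is bounded below only by $-C/\ve$. This is enough at the scale $r=\sqrt\ve$, where $g_\ve$ is comparable to the sub-Riemannian structure \cite{BBG,BBGM}. Thus $\X$ carries a one-parameter family of Ricci limit structures. Each of them is infinitesimally Euclidean and does not see the brackets, so we must let $\ve=r^2$ tend to zero together with the scale. Two observations make this possible. First, the limit energies are still affine in $\ve$, because the horizontal and vertical Laplacians commute. This gives $\X$ a horizontal cometric with Sobolev coefficients. Second, the first derivative of this cometric at a typical point defines a Carnot group, and lower semicontinuity of the dimension forces every blow-up to be that group. The differentiation of Sobolev functions follows Cheeger \cite{Ch}, and Lemma \ref{rigidity} is in the spirit of Honda \cite{Ho}.

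\medskip

Section \ref{sec:uniform} proves estimates for the canonical variation that are uniform in the foliation and in $\ve$. Section \ref{sec:limits} treats general limits and Section \ref{sec:sasaki} treats Sasakian ones. The results on Riemannian Ricci limit spaces that we use are stated in the Appendix, and are referred to as (A1)--(A6).

\section{Uniform estimates on totally geodesic foliations}\label{sec:uniform}

\subsection{Framework}

Let $(\M,g)$ be a complete connected Riemannian manifold with a Riemannian foliation whose leaves are totally geodesic. Let $\V$ be the tangent bundle of the leaves, of rank $m$, and let $\Ho=\V^\perp$, of rank $n$. We put
\[
N=n+m,\qquad Q=n+2m,
\]
and denote by $\mu$ the Riemannian volume.

Our notation is that of \cite{BGKT}. The Bott connection $\nabla$ has torsion $T(X,Y)=-\pi_\V[X,Y]$ for horizontal $X,Y$, and horizontal Ricci curvature $\Ric_\Ho$. For $Z\in\V$, the endomorphism $J_Z$ of $\Ho$ is given by $\langle J_ZX,Y\rangle=\langle Z,T(X,Y)\rangle$. We set $\mathbf J^2=\sum_aJ_{Z_a}^2$ and $\delta_\Ho T=-\sum_i(\nabla_{X_i}T)(X_i,\cdot)$, for orthonormal frames $Z_a$ of $\V$ and $X_i$ of $\Ho$.

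Fix $K\ge0$ and $\kappa,\rho_2>0$. Let $\mathcal M=\mathcal M(n,m,K,\kappa,\rho_2)$ be the class of these foliations for which
\begin{equation}\label{hyp}
\delta_\Ho T=0,\qquad \Ric_\Ho\ge-K,\qquad -\mathbf J^2\le\kappa,\qquad -\tfrac14\Tr(J_Z^2)\ge\rho_2|Z|^2\quad(Z\in\V).
\end{equation}
The last condition makes $\Ho$ bracket generating of step two. We write $d_0$ for the sub-Riemannian distance. Positive constants $c,C$ depend only on $n,m,K,\kappa,\rho_2$ unless stated otherwise.

Let $\Delta_\Ho,\Delta_\V$ be the horizontal and vertical Laplacians, and put $\Gamma_\Ho(f,f')=\langle\nabla_\Ho f,\nabla_\Ho f'\rangle$ and $\Gamma_\V(f,f')=\langle\nabla_\V f,\nabla_\V f'\rangle$. We write $\Gamma(f)$ for $\Gamma(f,f)$, and set
\[
\Gamma_\ve=\Gamma_\Ho+\ve\Gamma_\V,\qquad \Delta_\ve=\Delta_\Ho+\ve\Delta_\V .
\]
Under \eqref{hyp} the generalized curvature dimension inequality holds (\cite{BKW}, \cite[Section 2.6]{BGKT}): for every $s>0$ and smooth $f$,
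\begin{equation}\label{CD}
\tfrac12\Delta_\Ho\Gamma_s(f)-\Gamma_s(f,\Delta_\Ho f)\ge\tfrac1n(\Delta_\Ho f)^2-\Big(K+\frac\kappa s\Big)\Gamma_\Ho(f)+\rho_2\Gamma_\V(f).
\end{equation}

\subsection{Canonical variation of the metric}

For $0<\ve\le1$ let $g_\ve=g_\Ho\oplus\ve^{-1}g_\V$. Its Laplacian is $\Delta_\ve$ and its volume is $\ve^{-m/2}\mu$. We denote its distance by $d_\ve$, and the balls of $d_\ve$ by $B_\ve$, also for $\ve=0$. Clearly
\begin{equation}\label{bilip}
d_\ve\le d_{\ve'}\le\sqrt{\ve/\ve'}\,d_\ve\qquad(0<\ve'\le\ve).
\end{equation}
For $X\in\Ho$ and $Z\in\V$ one has \cite[Section 2.4]{BGKT}
\begin{equation}\label{ricci}
\Ric^{g_\ve}(X+Z,X+Z)=\Ric_\Ho(X,X)+\frac{\langle\mathbf J^2X,X\rangle}{2\ve}+\Ric_\V(Z,Z)-\frac{\Tr(J_Z^2)}{4\ve^2},
\end{equation}
where $\Ric_\V$ is the Ricci curvature of the leaves. We have assumed nothing on $\Ric_\V$. The next lemma shows that no assumption is needed.

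\begin{lemma}[Normalization of the leaves]\label{normal}
Let $\M\in\mathcal M$. There is a metric $g'_\V$ on $\V$, with $g_\V\le g'_\V\le Cg_\V$, such that $g_\Ho\oplus g'_\V$ belongs to $\mathcal M(n,m,K,C\kappa,\rho_2)$ and has leaves of non-negative sectional curvature. Its volume is a constant multiple of $\mu$.
\end{lemma}

\begin{proof}
Let $L$ be the universal cover of a leaf. It is complete. The Bott connection on $\Ho$ is flat along the leaves, so there is a parallel orthonormal frame $X_1,\dots,X_n$ of $\Ho$ along $L$. Locally the $X_i$ extend to basic horizontal fields. The flows of such fields map leaves to leaves isometrically \cite{He}. The same is then true of $[X_i,X_l]$ and of its horizontal part, which is basic. Hence $\xi_{il}=T(X_i,X_l)$ is a Killing field on $L$. By \eqref{hyp},
\begin{equation}\label{frame}
4\rho_2|Z|^2\le\sum_{i,l}\langle\xi_{il},Z\rangle^2\le n\kappa|Z|^2\qquad(Z\in TL).
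\end{equation}

Let $\mathfrak b$ be the space of bounded Killing fields on $L$. It is invariant under all isometries of $L$, so it is a Lie algebra. By \eqref{frame} it spans every tangent space, so $L$ is homogeneous. The John ellipsoid of the supremum norm defines an isometry invariant Euclidean norm on $\mathfrak b$. Since $\dim\mathfrak b\le m^2$, it satisfies $\|\xi\|_\infty\le\|\xi\|\le m\|\xi\|_\infty$. Let $g'_\V$ be the quotient metric under the evaluation maps $\mathfrak b\to T_yL$. Then $g_\V\le g'_\V$. By \eqref{frame}, each $v\in T_yL$ is the value at $y$ of a combination of the $\xi_{il}$ with supremum norm at most $C|v|$, so $g'_\V\le Cg_\V$. The space $(L,g'_\V)$ is the base of a Riemannian submersion from a Lie group with a bi-invariant metric. Its sectional curvature is therefore non-negative.

The construction is preserved by every isometry between universal covers of leaves, so $g'_\V$ is defined on the leaves themselves. Local isometries extend to these covers, which are complete, simply connected and analytic. Hence the flows of basic horizontal fields preserve $g'_\V$. It follows that $g'_\V$ is smooth on $\M$ and that the leaves remain totally geodesic. The tensors $T$, $\delta_\Ho T$ and $\Ric_\Ho$ do not depend on the vertical metric, and the last two bounds in \eqref{hyp} follow from $g_\V\le g'_\V\le Cg_\V$. Finally, the ratio of the two volumes is constant along leaves and along horizontal curves, hence constant.
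\end{proof}

This change does not affect $d_0$ or $\Delta_\Ho$, and multiplies $\mu$ by a constant between $1$ and $C$. \emph{From now on we assume $\Ric_\V\ge0$}, which is automatic when $m=1$. Then \eqref{ricci} gives
\begin{equation}\label{riclow}
\Ric^{g_\ve}\ge-\Big(K+\frac{\kappa}{2\ve}\Big)g_\ve .
\end{equation}
For $0<r\le1$, the rescaled metric $r^{-2}g_{r^2}$ belongs to $\mathcal M(n,m,r^2K,\kappa,\rho_2)$. Its volume is $r^{-Q}\mu$, and its distances are $d_{r^2\ve}/r$ for $0\le\ve\le1$.

\begin{lemma}\label{commute}
The heat semigroups of $g_1$ and $g_{1/2}$ commute.
\end{lemma}

\begin{proof}
The operators $\Delta_\Ho$ and $\Delta_\V$ commute on smooth functions \cite{BB}. By finite propagation speed, $\cos(t\sqrt{-\Delta_1})$ preserves $C_0^\infty(\M)$. By uniqueness for the wave equation, it commutes there with $\Delta_{1/2}$. Since $C_0^\infty(\M)$ is a core for $\Delta_{1/2}$, it commutes with $e^{s\Delta_{1/2}}$. The heat semigroup of $g_1$ is an average of these cosines.
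\end{proof}

\subsection{Distance and volume comparison}

Let $d_\V$ be the intrinsic distance of the leaves, with balls $B_\V$. We use the distance comparison theorem of Baudoin, Bonnefont, Garofalo and Munive \cite{BBGM}, which applies to $\mathcal M$ by \cite{BKW}. It states that
\begin{equation}\label{BBGM}
d_0\le C\,\omega(d_1),\qquad\text{where }\omega(t)=t+\sqrt t .
\end{equation}

\begin{lemma}\label{distance}
For $x,y\in\M$ and $0<\ve\le1$ there is $z\in\M$ with $d_0(x,z)\le d_\ve(x,y)$ and $d_\V(z,y)\le\sqrt\ve\,d_\ve(x,y)$. Consequently
\begin{equation}\label{uniform}
d_\ve\le d_0\le d_\ve+C\,\omega(\sqrt\ve\,d_\ve).
\end{equation}
\end{lemma}

\begin{proof}
We factor the geodesic flow as in \cite{GG}. The functions $h_\Ho=\frac12|\lambda|_\Ho^2$ and $h_\V=\frac12|\lambda|_\V^2$ on $T^*\M$ Poisson commute, because $\Delta_\Ho$ and $\Delta_\V$ commute. Their flows preserve $h_\Ho+h_\V$, so they are complete. Let $\lambda$ be the initial covector of a minimizing $g_\ve$-geodesic from $x$ to $y$ defined on $[0,1]$, so that $d_\ve(x,y)^2=2h_\Ho(\lambda)+2\ve h_\V(\lambda)$. Follow the flow of $h_\Ho$ and then that of $\ve h_\V$, each for time one. The projection is a horizontal curve of length $\sqrt{2h_\Ho(\lambda)}$ from $x$ to a point $z$, followed by a vertical curve of length $\ve\sqrt{2h_\V(\lambda)}$ from $z$ to $y$. This proves the first claim. Then \eqref{uniform} follows from \eqref{BBGM} and $d_1\le d_\V$.
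\end{proof}

For $0<r\le1$ and $R\ge1$, inequality \eqref{uniform} gives
\begin{equation}\label{balls}
B_{r^2}(x,cr)\subset B_0(x,r),\qquad B_0(x,Rr)\subset B_{r^2}(x,Rr)\subset B_0(x,C_Rr).
\end{equation}
With \eqref{riclow} and the Bishop--Gromov inequality for $g_{r^2}$, we recover the doubling property
\begin{equation}\label{doubling}
\mu(B_0(x,Rr))\le C_R\,\mu(B_0(x,r)).
\end{equation}

\begin{lemma}\label{volume}
Let $x\in\M$ and $0<r\le1$.
\begin{enumerate}[\rm(a)]
\item The ball $B_1(x,r)$ is covered by at most $Cr^{-m}$ balls of $d_0$ of radius $Cr$.
\item One has $c\,r^Q\mu(B_0(x,1))\le\mu(B_0(x,r))\le Cr^Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By Lemma \ref{distance}, each point of $B_1(x,r)$ is at $d_0$-distance less than $r$ from $B_\V(x,r)$. Since $\Ric_\V\ge0$, the latter ball is covered by $Cr^{-m}$ leaf balls of radius $r^2$. These have $d_0$-diameter at most $Cr$ by \eqref{BBGM}.

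(b) The upper bound is Bishop's inequality for $g_{r^2}$, whose volume is $r^{-m}\mu$. For the lower bound, let $v(y')$ be the leaf volume of $B_\V(y',2r)$. For $y,y'$ in the same leaf, put
\[
G(y,y')=\mathbf 1_{B_1(x,r)}(y)\,\mathbf 1_{B_0(x,Cr)}(y')\,\mathbf 1_{\{d_\V(y,y')<2r\}}\,v(y')^{-1}.
\]
The leafwise integral of $G$ in $y$ is at most $\mathbf 1_{B_0(x,Cr)}(y')$. Given $y\in B_1(x,r)$, Lemma \ref{distance} provides $z\in B_0(x,r)$ with $d_\V(z,y)<r$. For $C$ large, $B_\V(z,r^2)$ lies in $B_0(x,Cr)\cap B_\V(y,2r)$. The Bishop--Gromov inequality in the leaf then shows that the leafwise integral of $G$ in $y'$ is at least $(r/3)^m$.

Locally $\mu$ is the product of the leaf volume and a holonomy invariant transverse measure. So the two leafwise integrals have the same integral against $\mu$, and
\[
(r/3)^m\mu(B_1(x,r))\le\mu(B_0(x,Cr)).
\]
We conclude by \eqref{doubling} and the Bishop--Gromov inequality for $g_1$.
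\end{proof}

\section{Limits of totally geodesic foliations}\label{sec:limits}

Let $\M_j\in\mathcal M$, $p_j\in\M_j$ and $\mm_j=\mu_j/\mu_j(B_0(p_j,1))$. By \eqref{doubling}, a subsequence converges in the pointed measured Gromov--Hausdorff sense:
\[
(\M_j,d_0,\mm_j,p_j)\longrightarrow(\X,d_0,\mm,p).
\]
We call $\X$ a \emph{limit space}, and say that the sequence \emph{collapses} if $\mu_j(B_0(p_j,1))\to0$. A \emph{tangent cone} at $x\in\X$ is a subsequential limit, as $r\to0$, of the spaces
\[
\X^r=\big(\X,\ d_0/r,\ \mm/\mm(B_0(x,r)),\ x\big).
\]
Carnot groups carry a left invariant sub-Riemannian distance and a Haar measure. Those of step one are the Euclidean spaces. We write $\Hs^s$ for the Hausdorff measure of $d_0$, defined with the gauge $\diam^s$.

\begin{theorem}[Tangent cones]\label{tangent}
Let $\X$ be a limit space. There is an integer $k\le n+m$ such that, at $\mm$-almost every $x$, the tangent cone is unique and is a Carnot group $\G_x$ of step at most two and topological dimension $k$.
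\end{theorem}

\begin{theorem}[Rectifiability]\label{rect}
Let $\eta>0$. Up to an $\mm$-null set, $\X$ is a countable union of Borel sets $E$ with the following properties. The space $(E,d_0)$ is $(1+\eta)$-bi-Lipschitz equivalent to a subset of a $k$-dimensional sub-Riemannian manifold of step at most two, given by a $C^1$ orthonormal frame of some constant rank $k_1$. On $E$, the measures $\mm$ and $\Hs^{2k-k_1}$ are mutually absolutely continuous.
\end{theorem}

\begin{theorem}[Dimension gap]\label{gap}
Exactly one of the following holds.
\begin{enumerate}[\rm(a)]
\item The sequence collapses, $k\le n+m-1$, and $\X$ has Hausdorff dimension at most $Q-1$.
\item One has $\liminf_j\mu_j(B_0(p_j,1))>0$, and $\mm$ is locally Ahlfors $Q$-regular. For almost every $x$, the layers of $\G_x$ have dimensions $n$ and $m$. Outside a closed set of Hausdorff dimension at most $Q-2$, the space $\X$ is a topological manifold of dimension $n+m$.
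\end{enumerate}
\end{theorem}

\begin{theorem}[Spectral convergence]\label{spectrum}
Suppose that $\X$ is compact and is not a point. Then the Cheeger energy of $(\X,d_0,\mm)$ is a quadratic form with discrete spectrum. For each $l$, the $l$-th eigenvalue of $-\Delta_\Ho$ on $\M_j$ converges to the $l$-th eigenvalue of this form.
\end{theorem}

In the proofs we pass to subsequences freely. The first three theorems are trivial when $\X$ is a point, so we exclude this case.

\subsection{Canonical variation of a limit space}\label{sec:calculus}

Fix Borel Gromov--Hausdorff approximations $\iota_j$ from larger and larger balls of $\M_j$ to $\X$. The distances $d_\ve$ of $\M_j$ are $1$-Lipschitz for $d_0$ in each variable and satisfy \eqref{bilip}. By the Arzel\`a--Ascoli theorem we may assume that, for every $\ve\in(0,1]$, they converge uniformly on bounded sets to a function $d_\ve$ on $\X\times\X$.

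Inequalities \eqref{bilip} and \eqref{uniform} pass to the limit. So the $d_\ve$ are mutually bi-Lipschitz distances that increase to $d_0$, with the same topology and the same bounded sets as $d_0$. Properties \eqref{balls} and \eqref{doubling} hold on $\X$ as well. The maps $\iota_j$ also realize the convergence
\[
(\M_j,d_\ve,\mm_j,p_j)\longrightarrow(\X,d_\ve,\mm,p).
\]
Hence $(\X,d_\ve,\mm)$ is a Ricci limit space with the lower bound \eqref{riclow}, and convergence of functions has the same meaning for all $\ve$.

Let $\Gamma_\ve$, $\Delta_\ve$ and $P_t^\ve$ be the carr\'e du champ, Laplacian and heat semigroup of $(\X,d_\ve,\mm)$. By \eqref{bilip}, the Sobolev space $W^{1,2}$ does not depend on $\ve$, and
\[
\ve\Gamma_1(f)\le\Gamma_\ve(f)\le\Gamma_1(f).
\]
By (A3), the essential dimension does not depend on $\ve$ either. We call it $k$.

The space $\X^r$ is a limit of rescaled foliations, and its distances are $d_{r^2\ve}/r$. By the same compactness argument, whenever $\X^{r_i}$ converges to a tangent cone $\Y$, we may assume that all these distances converge too. By a diagonal argument, $\Y$ is itself a limit space of foliations that satisfy \eqref{hyp} with constants $K_j\to0$. By (A3), its essential dimension is at most $k$.

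Fix $\chi\in C_0^\infty(1,2)$ with $\chi\ge0$ and $\int\chi=1$. For $\delta>0$ put, on $\X$ and on $\M_j$,
\[
S_\delta^\ve=\int P^\ve_{\delta t}\,\chi(t)\,dt,\qquad S_\delta=S^1_\delta S_\delta^{1/2}.
\]
A \emph{test function} on $\X$ is a function $f=S_\delta f^0$ with $f^0\in C_c(X)$, where $C_c(X)$ denotes the continuous compactly supported functions on $\X$. Its \emph{approximants} are $f_j=S_\delta(f^0\circ\iota_j)$.

\begin{lemma}\label{test}
Test functions are bounded, $d_1$-Lipschitz and dense in $W^{1,2}$. For test functions $f,f'$ and all $\ve\in(0,1]$,
\[
\Gamma_\ve(f,f')=\Gamma_\Ho(f,f')+\ve\Gamma_\V(f,f'),\qquad\Delta_\ve f=\Delta_\Ho f+\ve\Delta_\V f,
\]
where $\Gamma_\Ho,\Gamma_\V,\Delta_\Ho,\Delta_\V$ denote the weak limits of the corresponding quantities for the approximants. All four functions are bounded, and the first two belong to $W^{1,2}$.
\end{lemma}

\begin{proof}
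By (A2), $f_j\to f$ strongly in $L^2$. By Lemma \ref{commute}, the two factors of $S_\delta$ commute on $\M_j$, and therefore on $\X$. We have
\[
\Delta_\ve S^\ve_\delta=-\delta^{-1}\int P^\ve_{\delta t}\,\chi'(t)\,dt,
\]
and a similar formula for $\Delta_\ve^2S^\ve_\delta$. Put the appropriate factor of $S_\delta$ on the left and use (A1). We find that $f_j$, $\Delta_1f_j$, $\Delta_1^2f_j$ and $\Delta_{1/2}f_j$ are bounded in $L^\infty$, in $W^{1,2}$ and in Lipschitz norm, uniformly in $j$. The same bounds hold for $f$.

On $\M_j$, both $\Delta_\ve f_j$ and $\Gamma_\ve(f_j,f'_j)$ are affine in $\ve$. In particular $\Delta_\ve f_j$ is uniformly bounded for every $\ve$. So (A2) applies for every $\ve$ and gives the two identities. The functions $\Gamma_\Ho(f,f')$ and $\Gamma_\V(f,f')$ are linear combinations of $\Gamma_1(f,f')$ and $\Gamma_{1/2}(f,f')$, which belong to $W^{1,2}$ by (A5). Finally, each factor of $S_\delta$ is bounded on $W^{1,2}$ uniformly in $\delta$, and tends strongly to the identity as $\delta\to0$. This gives the density.
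\end{proof}

\subsection{A rigidity lemma}

\begin{lemma}\label{rigidity}
Let $(\Y,d,\mm)$ be a Ricci limit space of essential dimension at most $k$, and let $q$ be a smooth positive definite cometric on $\R^k$. Let $F:\Y\to\R^k$ be locally Lipschitz, with locally bounded Laplacian, and suppose that
\[
\Gamma(F_\alpha,F_\beta)=q^{\alpha\beta}(F)\quad\text{almost everywhere.}
\]
Then $F$ is an isometry onto the Riemannian manifold $(\R^k,q)$.
\end{lemma}

\begin{proof}
Let $y_i\to y$ and $s_i\to0$. Along a subsequence, the spaces $(\Y,d/s_i,y_i)$ converge to a space of essential dimension at most $k$. The maps $(F-F(y_i))/s_i$ are locally uniformly Lipschitz and their Laplacians tend to zero. By (A2) they converge to a harmonic map with constant Gram matrix $q(F(y))$. By (A4) this map is an isometry onto $\R^k$ with the constant cometric $q(F(y))$.

Take $s_i=d(y_i,y_i')$, where $y_i\ne y'_i$ both tend to $y$. We get
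\[
d_q(F(y_i),F(y_i'))/d(y_i,y_i')\to1 .
\]
So $F$ is locally injective and preserves the length of curves.

The map $F$ is also open. Let $B$ be a small closed ball centered at $y$ on which $F$ is injective. If $z$ is close enough to $F(y)$, the minimum of $|F-z|$ on $B$ is attained at an interior point. The blow-ups of $F$ at that point are surjective, so the minimum is zero.

Thus $F$ is a length preserving local homeomorphism, hence a local isometry. It makes $\Y$ a complete connected Riemannian manifold, so it is a covering. Since $\R^k$ is simply connected, $F$ is an isometry.
\end{proof}

\subsection{Proof of Theorem \ref{tangent}}\label{sec:blowup}

\emph{Step 1: Charts.} For test functions $F=(f_1,\dots,f_k)$, consider the matrices
\[
H=\big(\Gamma_\Ho(f_\alpha,f_\beta)\big),\qquad V=\big(\Gamma_\V(f_\alpha,f_\beta)\big).
\]
By Lemma \ref{test} they are non-negative and bounded on $\X$, with entries in $W^{1,2}$. By (A3), $\X$ is covered up to a null set by countably many Borel sets $E$ such that, for some choice of $F$, the matrix $H+V$ is invertible on $E$ and $H$ has constant rank $k_1$ on $E$. Fix such $E$ and $F$, and put $k_2=k-k_1$.

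\medskip

\emph{Step 2: Differentiating the horizontal cometric.} Let $h$ be an entry of $H$. For $a\in\R^k$, the function $\Gamma_1(h-a\cdot F)$ is a quadratic polynomial in $a$ with integrable coefficients. By (A3), at almost every $x\in E$ it vanishes for a unique $a=a_h(x)$. We call such an $x$ \emph{good} if, with respect to $d_0$-balls, it is a density point of $E$ and a Lebesgue point of $H$, of $V$ and of all these coefficients. Almost every point of $E$ is good, by \eqref{doubling}.

Fix a good point $x$ and let $\psi=h-a_h(x)\cdot F$. The mean of $\Gamma_1(\psi)$ over $B_0(x,r)$ tends to zero. We apply the Poincar\'e inequality of $d_{r^2}$ on $B_{r^2}(x,r)$, whose constant is independent of $r\le1$ by \eqref{riclow} and (A1). Using \eqref{balls}, \eqref{doubling} and $\Gamma_{r^2}\le\Gamma_1$, we obtain
\[
\fint_{B_0(x,r)}\Big|\psi-\fint_{B_0(x,r)}\psi\Big|\,d\mm\le Cr\Big(\fint_{B_0(x,Cr)}\Gamma_1(\psi)\,d\mm\Big)^{1/2}=o(r).
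\]
Summing over the radii $2^{-i}r$, we may replace the inner mean by $\psi(x)$. Thus
\begin{equation}\label{taylor}
\fint_{B_0(x,r)}\big|h-h(x)-a_h(x)\cdot(F-F(x))\big|\,d\mm=o(r).
\end{equation}

\emph{Step 3: Anisotropic rescaling.} The form $V(x)$ is positive definite on the kernel of $H(x)$. So we can replace $F-F(x)$, by an invertible linear change depending on $x$, with a map
\[
(u,w)=(u_1,\dots,u_{k_1},w_1,\dots,w_{k_2})
\]
for which the blocks of $H$ and $V$ satisfy
\[
H_{uu}(x)=I,\qquad H_{uw}(x)=0,\qquad H_{ww}(x)=0,\qquad V_{ww}(x)=I .
\]
On $\X^r$ consider $u^r=u/r$ and $w^r=w/r^2$. The operators of $\X^r$ are $r^2\Gamma_{r^2\ve}$ and $r^2\Delta_{r^2\ve}$. By Lemma \ref{test}, the Gram matrix of $(u^r,w^r)$ for the parameter $\ve$ is
\begin{equation}\label{gram}
\begin{pmatrix}
H_{uu}+\ve r^2V_{uu}& r^{-1}H_{uw}+\ve rV_{uw}\\[2pt]
r^{-1}H_{wu}+\ve rV_{wu}& r^{-2}H_{ww}+\ve V_{ww}
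\end{pmatrix}.
\end{equation}
The Laplacian of $u^r$ is $O(r)$ and that of $w^r$ is $O(1)$, uniformly on $\X^r$.

Below, convergence and boundedness in measure refer to the balls of $\X^r$ of any fixed radius, as $r\to0$. We have $H_{uu}\to I$ and $V_{ww}\to I$ in measure. Since $F$ is Lipschitz for $d_0$, formula \eqref{taylor} shows that $r^{-1}H_{uw}$ is bounded in measure. Outside a set whose measure tends to zero, $H$ has rank $k_1$ and $H_{uu}$ is invertible. There the Schur complement vanishes:
\begin{equation}\label{schur}
H_{ww}=H_{wu}H_{uu}^{-1}H_{uw}.
\end{equation}
Hence $r^{-2}H_{ww}$ is bounded in measure, and so is the whole matrix \eqref{gram}.

\medskip

\emph{Step 4: Quadratic growth.} We claim that $|w|\le C(x)\,d_0(x,\cdot)^2$. Put
\[
\Phi(r)=\sup_{s\ge r}\ s^{-2}\sup_{B_0(x,s)}|w| .
\]
This is finite and non-increasing, because $w$ is bounded. Suppose that $\Phi(r)\to\infty$ as $r\to0$. Choosing radii at which the supremum is nearly attained, we find $r_i\to0$ with
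\[
r_i^{-2}\sup_{B_0(x,r_i)}|w|\ge\Phi(r_i)/2 .
\]
On $\X^{r_i}$, the map $v_i=w^{r_i}/\Phi(r_i)$ vanishes at $x$. Its norm is at most $R^2$ on the ball of radius $R\ge1$, and has supremum at least $1/2$ on the unit ball. For $\ve=1$, its Laplacian tends to zero uniformly, so by (A1) the $v_i$ are locally uniformly Lipschitz. By Step 3 their Gram matrices tend to zero in measure, hence locally in $L^1$. By (A2), a subsequence converges locally uniformly to a map with zero gradient. This map is constant and vanishes at the base point, which is a contradiction. So $\Phi$ is bounded and the claim holds.

\medskip

\emph{Step 5: The limit.} By Step 4, $w/r\to0$ locally uniformly on $\X^r$. So \eqref{taylor} gives
\[
r^{-1}H_{uw}-\ell(u^r)\to0\quad\text{in measure},
\]
where $\ell=(\ell_{ib})$ is a matrix of linear forms on $\R^{k_1}$ that depends only on $x$. Define vector fields and cometrics on $\R^k$ by
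\[
X_i=\partial_{u_i}+\sum_b\ell_{ib}(u)\,\partial_{w_b},\qquad
q_\ve=\sum_iX_i\otimes X_i+\ve\sum_b\partial_{w_b}\otimes\partial_{w_b}.
\]
The brackets $[X_i,X_l]$ are constant combinations of the $\partial_{w_b}$. So the $X_i$ and $\partial_{w_b}$ are the left invariant fields of a nilpotent group structure $\G_x$ on $\R^k$, of step at most two and with identity $0$. By \eqref{schur}, the difference between \eqref{gram} and $q_\ve(u^r,w^r)$ tends to zero in measure.

Let $\Y=\lim\X^{r_i}$ be any tangent cone at $x$. The maps $(u^{r_i},w^{r_i})$ and their Laplacians are locally uniformly bounded. By (A1), so are their Gram matrices, for each fixed $\ve$. By (A2), a subsequence converges locally uniformly to a map $F_\infty=(u^\infty,w^\infty):\Y\to\R^k$. For every $\ve$ this map has locally bounded Laplacian, its Gram matrix is $q_\ve(F_\infty)$, and $\Delta_\ve u^\infty=0$. By Lemma \ref{rigidity},
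\begin{equation}\label{iso}
F_\infty:(\Y,d_\ve)\longrightarrow(\G_x,q_\ve)\quad\text{is an isometry for every }\ve\in(0,1].
\end{equation}
Let $\ve\downarrow0$. The distances on the left increase to $d_0$. Those on the right increase to the control distance $d_{\G_x}$ of the fields $X_i$, which is therefore finite. So the $X_i$ generate the Lie algebra, and $\G_x$ is a Carnot group with layers of dimensions $k_1$ and $k_2$. The map $F_\infty$ is an isometry from $(\Y,d_0)$ onto it.

Let $\nu$ be the image under $F_\infty$ of the measure of $\Y$. Testing $\Delta_1u_i^\infty=0$ against $\phi\circ F_\infty$ gives $\int X_i\phi\,d\nu=0$ for all $\phi\in C_0^\infty(\R^k)$. So $\nu$ is invariant under the flows of the $X_i$, which generate all right translations. Thus $\nu$ is a Haar measure. As spheres in $\G_x$ are null, it gives mass one to the unit ball. Since $\G_x$ does not depend on the sequence $r_i$, the theorem is proved. \qed

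\subsection{Proof of Theorem \ref{rect}}

We keep the notation of Section \ref{sec:blowup}. The dilations $(u,w)\mapsto(ru,r^2w)$ are homotheties of $\G_x$. Blowing up at the scale $r=d_0(x,y)$, we deduce that at a good point $x$,
\begin{equation}\label{asym}
d_0(x,y)=(1+o(1))\,d_{\G_x}\big(0,(u(y),w(y))\big)\qquad\text{as }y\to x.
\end{equation}
We shall construct a sub-Riemannian structure on an open subset of $\R^k$ with the same expansion. We may split $E$ into countably many Borel sets and discard null sets.

Let $x\in E$ be a Lebesgue point of $H+V$ for $d_1$-balls. By (A2) and (A4), every $d_1$-blow-up of $F$ at $x$ is an isometry onto $\R^k$ with the cometric $(H+V)(x)$. Hence $\liminf_{y\to x}|F(y)-F(x)|/d_1(x,y)>0$. After splitting, $F$ is therefore bi-Lipschitz on $(E,d_1)$. By (A3) we may assume that $F_*(\mm|_E)$ is absolutely continuous with respect to Lebesgue measure. By (A1) we may assume that $H$ is Lipschitz on $(E,d_1)$. We may also assume that a fixed principal $k_1\times k_1$ block $H_{11}$ is invertible on $E$.

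A Lipschitz function on a subset of $\R^k$ agrees with a $C^1$ function outside a set of arbitrarily small measure \cite[3.1.16]{Fe}. After splitting again, there are $C^1$ matrices $\tilde H_{11}$ and $\tilde H_{12}$ on $\R^k$, the first one symmetric, with $\tilde H_{11}\circ F=H_{11}$ and $\tilde H_{12}\circ F=H_{12}$ on $E$. On the open set where $\tilde H_{11}>0$, put
\[
\tilde H_{21}=\tilde H_{12}^{T},\qquad \tilde H_{22}=\tilde H_{21}\tilde H_{11}^{-1}\tilde H_{12}.
\]
Then $\tilde H$ is a $C^1$ cometric of rank $k_1$, and $\tilde H\circ F=H$ on $E$. By the chain rule and the locality of differentials, for almost every $x\in E$ the vectors $a_h(x)$ are the gradients of the entries of $\tilde H$ at $F(x)$.

Fix such a good point $x$ and use the affine coordinates $(u,w)$ of Step 3 on $\R^k$. Near the origin, an orthonormal frame for $\tilde H$ is
\[
\tilde H_{uu}^{1/2}\,\partial_u+\tilde H_{uu}^{-1/2}\tilde H_{uw}\,\partial_w .
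\]
Its brackets at the origin are those of the $X_i$, so it has step at most two there. Let $\Omega$ be the open set where $\tilde H$ has step at most two, and let $\tilde d$ be its control distance on each component of $\Omega$.

Multiply the frame by $r$ and pull it back by $(u,w)\mapsto(ru,r^2w)$. As $r\to0$, the resulting frames converge locally uniformly to $(X_i)$, with locally bounded Lipschitz constants. Control distances converge locally uniformly under such convergence, since the limit frame is smooth, bracket generating and defines a complete distance \cite{ALN}. Hence \eqref{asym} also holds with $\tilde d(F(x),F(y))$ on the left, and
\[
\lim_{y\to x}\frac{\tilde d(F(x),F(y))}{d_0(x,y)}=1\qquad\text{for almost every }x\in E .
\]
Consider the set of $x\in E$ for which this ratio lies in $[(1+\eta)^{-1},1+\eta]$ whenever $0<d_0(x,y)<1/i$. Cut it into pieces of diameter less than $1/i$. The map $F$ is $(1+\eta)$-bi-Lipschitz on each piece, and as $i$ varies the pieces cover almost all of $E$.

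The same rescaling applies at every point $z\in\Omega$. It shows that the Lebesgue measure of the $\tilde d$-ball of center $z$ and radius $r$ is comparable to $r^{k_1+2k_2}$ as $r\to0$. By the density theorems \cite[2.10.19]{Fe}, the Hausdorff measure of $\tilde d$ of dimension $k_1+2k_2=2k-k_1$ is $\sigma$-finite and equivalent to Lebesgue measure. So on each piece $\mm$ has a density with respect to $\Hs^{2k-k_1}$. We discard the $\mm$-null set where this density vanishes. \qed

\subsection{Proof of Theorem \ref{gap}}

Lemma \ref{volume}(a) passes to the limit. It shows that for every $A\subset\X$ the Hausdorff dimensions satisfy
\begin{equation}\label{dims}
\dim(A,d_0)\le\dim(A,d_1)+m .
\end{equation}
By \eqref{balls} and \eqref{doubling}, a sequence collapses for $d_0$ if and only if it collapses for $d_1$.

If a subsequence collapses, (A6) gives $k\le\dim(\X,d_1)\le N-1$. Then $\dim(\X,d_0)\le Q-1$ by \eqref{dims}.

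Suppose that $\mu_j(B_0(p_j,1))$ is bounded below along a subsequence. Then $k=N$ by (A6). By Lemma \ref{volume}(b) and \eqref{doubling}, $\mm(B_0(x,r))$ is comparable to $r^Q$, uniformly for $r\le1$ and $x$ in a bounded set. So $\X$ and its tangent cones have Hausdorff dimension $Q$. At a good point we get $k_1+k_2=n+m$ and $k_1+2k_2=n+2m$, that is, $(k_1,k_2)=(n,m)$. The last assertion of (b) follows from (A6) and \eqref{dims}.

The two cases give different Hausdorff dimensions, so they cannot both occur for subsequences of one convergent sequence. \qed

\subsection{Proof of Theorem \ref{spectrum}}

For large $j$ the manifold $\M_j$ is compact. It has an orthonormal basis of joint eigenfunctions, with $-\Delta_\Ho f=\lambda f$ and $-\Delta_\V f=\lambda'f$. Integrating \eqref{CD} gives
\[
\lambda(\lambda+s\lambda')\ge-(K+\kappa/s)\lambda+\rho_2\lambda'\qquad(s>0).
\]
If $\lambda=0$ then $\lambda'=0$. Otherwise we take $s=\rho_2/(2\lambda)$. In both cases $\lambda'\le C(\lambda+\lambda^2)$. So the $l$-th eigenvalue $\lambda_l^\ve$ of $-\Delta_\ve$ on $\M_j$ satisfies
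\begin{equation}\label{eigen}
\lambda_l^0\le\lambda_l^\ve\le\lambda_l^0+C\ve\,\lambda_l^0(1+\lambda_l^0).
\end{equation}
By (A2), $\lambda^\ve_l(\M_j)\to\lambda^\ve_l(\X)$ for each $\ve>0$. In particular $\lambda_l^0(\M_j)$ is bounded in $j$, and \eqref{eigen} gives
\[
\lim_{j\to\infty}\lambda_l^0(\M_j)=\lim_{\ve\to0}\lambda_l^\ve(\X).
\]

If complete distances increase to a distance with the same topology, their Cheeger energies converge in the sense of Mosco \cite{LP}. So the Cheeger energy $\mathcal E_0$ of $d_0$ is the Mosco limit of the quadratic energies $\mathcal E_\ve$, and is quadratic. Let $\lambda_l^0(\X)$ be its min-max values. Since $\mathcal E_0\le\mathcal E_\ve$, we have $\lambda_l^0(\X)\le\lambda_l^\ve(\X)$. Recovery sequences give $\limsup_{\ve\to0}\lambda_l^\ve(\X)\le\lambda_l^0(\X)$. Hence $\lambda_l^0(\M_j)\to\lambda_l^0(\X)$. Finally, \eqref{eigen} with $\ve=1$ passes to the limit and shows that $\lambda_l^0(\X)\to\infty$ as $l\to\infty$. \qed

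\section{Limits of Sasakian foliations}\label{sec:sasaki}

In this section $\M_j$ is a complete Sasakian manifold of dimension $n+1$ with its Reeb foliation. The Bott connection is the Tanaka--Webster connection, $\delta_\Ho T=0$ and $\mathbf J^2=-I$ (see \cite[Section 3]{BGKT}). So \eqref{hyp} reduces to $\Ric_\Ho\ge-K$, with
\[
m=1,\qquad\kappa=1,\qquad\rho_2=n/4 .
\]
Let $\mathbb H$ be the Heisenberg group of dimension $n+1$ with its standard Sasakian structure.

\begin{theorem}[Volume convergence and collapse]\label{sasaki}
Suppose that $\Ric_\Ho\ge-K$ on $\M_j$, and that $(\M_j,d_0,p_j)\to(\X,d_0,p)$ in the pointed Gromov--Hausdorff sense. Then the measures $\Hs^{n+2}$ of $\M_j$ converge weakly to the measure $\Hs^{n+2}$ of $\X$. Moreover, let $\mm$ be any subsequential limit of the $\mm_j$.
\begin{enumerate}[\rm(a)]
\item If the sequence collapses, there is $k\le n$ such that the tangent cone is $\R^k$ at $\mm$-almost every point.
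\item Otherwise $\mm$ is a constant multiple of $\Hs^{n+2}$, and the tangent cone is $\mathbb H$ at almost every point.
\end{enumerate}
\end{theorem}

\begin{corollary}[Topological stability]\label{stability}
Suppose that $\Ric_\Ho\ge-K$ on $\M_j$, and that $(\M_j,d_0)$ converges in the Gromov--Hausdorff sense to a compact smooth equiregular sub-Riemannian manifold $\X$ which is not Riemannian. Then $\X$ has dimension $n+1$, and $\M_j$ is diffeomorphic to $\X$ for all large $j$.
\end{corollary}

\subsection{Curvature bounds on the tangent cones}

The metric $q_1$ makes $\G_x$ a totally geodesic foliation, whose leaves are the cosets of the second layer. So the tensors $J_Z$ and $\mathbf J^2$ are defined on $\G_x$. The next result holds for all $m$, under our normalization $\Ric_\V\ge0$.

\begin{proposition}\label{bounds}
At every good point $x$ of a limit space, the group $\G_x$ satisfies $-\mathbf J^2\le\kappa$ and $-\frac14\Tr(J_Z^2)\ge\rho_2|Z|^2$.
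\end{proposition}

\begin{proof}
A tangent cone $\Y$ at $x$ is a limit space of foliations with constants $K_j\to0$. Let $f$ and $\phi$ be test functions on $\Y$, with $\phi=S_\delta\phi^0$ and $\phi^0\ge0$. Bochner's formula for $g_1$ and \eqref{ricci} show that the approximants satisfy
\begin{align*}
\int\Big(\tfrac12\Gamma_1(f_j)\,\Delta_1\phi_j&-\phi_j\,\Gamma_1(f_j,\Delta_1f_j)\Big)\,d\mm_j\\
&\ge\int\phi_j\Big(\rho_2\Gamma_\V(f_j)-\big(K_j+\tfrac\kappa2\big)\Gamma_\Ho(f_j)\Big)\,d\mm_j .
\end{align*}
The integration by parts is legitimate because $\Gamma_1(f_j)\in W^{1,2}$. By (A2) and the proof of Lemma \ref{test}, $\phi_j$ and $\Delta_1\phi_j$ converge strongly in $L^2$. The other factors are bounded in $L^2$ and converge weakly. So the inequality holds on $\Y$, with $0$ in place of $K_j$.

By \eqref{iso} we may identify $\Y$, with all its structures, with $\G_x$. Take $f=S_\delta f^0$ with $f^0,\phi^0\in C_0^\infty(\G_x)$, and let $\delta\to0$. Then $f\to f^0$ and $\phi\to\phi^0$ in all Sobolev norms, because $S_\delta$ commutes with $\Delta_1$. Since $\phi^0\ge0$ is arbitrary, Bochner's formula on $\G_x$ gives the pointwise bound
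\[
|\mathrm{Hess}\,f^0|^2+\Ric^{q_1}(\nabla f^0,\nabla f^0)\ge\rho_2\Gamma_\V(f^0)-\tfrac\kappa2\Gamma_\Ho(f^0).
\]
Choose $f^0$ with zero Hessian and any prescribed horizontal or vertical gradient at the identity. Formula \eqref{ricci} on $\G_x$, where $\Ric_\Ho=0$ and $\Ric_\V=0$, gives the two bounds.
\end{proof}

\subsection{Proof of Theorem \ref{sasaki}}

Let $x$ be a good point. Taking traces in Proposition \ref{bounds}, we get
\[
nk_2\le-\Tr\,\mathbf J^2\le k_1 .
\]
Also $k_1+k_2=k\le n+1$. So if $k_2\ge1$, then $k_2=1$, $k_1=n$ and $\mathbf J^2=-I$. In that case $(\G_x,q_1)$ is $\mathbb H$ with its Sasakian metric.

If the sequence collapses, Theorem \ref{gap} gives $k\le n$, and hence $k_2=0$. This is (a). If it does not, Theorem \ref{gap} gives $k_2=1$, and almost every tangent cone is $\mathbb H$.

Suppose that the sequence does not collapse, and let $\mu$ be a subsequential limit of the volumes $\mu_j$. It is a multiple of a limit $\mm$ of the $\mm_j$. We claim that
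\begin{equation}\label{haus}
\mu=\beta\,\Hs^{n+2},\qquad\beta=\sup_{A\subset\mathbb H}\frac{\mathrm{vol}(A)}{(\diam A)^{n+2}},
\end{equation}
where $A$ runs over the compact sets of positive $d_0$-diameter.

Let $x$ be a good point. The measure $r^{-Q}\mu$ on $\X^r$ is a limit of volumes of rescaled Sasakian manifolds. By Ahlfors regularity, a diagonal argument and (A6), it converges to the Riemannian volume of $\mathbb H$ as $r\to0$. It follows that
\begin{equation}\label{federer}
\limsup_{x\in A,\ \diam A\to0}\frac{\mu(A)}{(\diam A)^{n+2}}=\beta,
\end{equation}
where $A$ runs over the compact subsets of $\X$. For the upper bound, rescale the sets $A$ to diameter one and take a Hausdorff limit. For the lower bound, take a nearly optimal set in $\mathbb H$ containing the identity, and pull back a small neighborhood of it.

By Ahlfors regularity, $\Hs^{n+2}=\theta\mu$ with $\theta$ locally bounded above and below. If $\mu$ is replaced by $\Hs^{n+2}$, the left side of \eqref{federer} equals one almost everywhere \cite[2.10.17, 2.10.18]{Fe}. At Lebesgue points of $\theta$ this gives $\theta\beta=1$. This proves \eqref{haus}, and with it (b).

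Applying \eqref{haus} to a constant sequence, we see that $\mu_j=\beta\Hs^{n+2}$ on each $\M_j$. Since the limit in \eqref{haus} does not depend on the subsequence, the Hausdorff measures converge in case (b). In case (a), $\mu_j$ tends to zero on bounded sets by \eqref{doubling}, and $\Hs^{n+2}(\X)=0$ by Theorem \ref{gap}. \qed

\subsection{Proof of Corollary \ref{stability}}

It is enough to prove the conclusion along a subsequence of any given subsequence. All tangent cones of $\X$ are non-abelian Carnot groups of the same topological dimension as $\X$ \cite{Mi}. So we are in case (b) of Theorem \ref{sasaki}. Thus $\X$ has dimension $n+1$, its distribution has rank $n$ and step two, and $\mm(B_0(x,r))$ is bounded by a multiple of $r^{n+2}$.

Let $\varphi_t$ be the Reeb flow of $\M_j$. It acts by isometries of $d_0$, and
\begin{equation}\label{infconv}
d_1(x,y)^2=\min_{t\in\R}\big\{d_0(\varphi_tx,y)^2+t^2\big\}.
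\end{equation}
To see this, write a curve as $\varphi_{t(s)}\gamma(s)$ with $\gamma$ horizontal. Its squared speed is $|\gamma'|^2+t'^2$.

By \eqref{BBGM}, $d_0(x,\varphi_tx)\le C\omega(|t|)$. So along a subsequence the Reeb flows converge to a continuous one-parameter group $\varphi_t$ of isometries of $\X$, and \eqref{infconv} holds on $\X$. Isometries of equiregular manifolds are smooth \cite{CL}, so $\varphi_t$ is the flow of a smooth vector field $Z$.

Suppose that $Z(x)$ is horizontal at some point $x$. Then $d_0(x,\varphi_tx)=O(|t|)$ by the ball-box theorem. By \eqref{infconv}, the ball $B_1(x,r)$ lies in a $d_0$-ball of radius $O(r)$, and has measure $O(r^{n+2})$. This contradicts the Bishop--Gromov inequality on $(\X,d_1,\mm)$, which bounds this measure below by a multiple of $r^{n+1}$.

So $Z$ is everywhere transverse. Declaring it a unit normal to the distribution defines a smooth Riemannian metric on $\X$. Its distance is given by \eqref{infconv}, so it is $d_1$. The manifolds $(\M_j,g_1)$ have Ricci curvature bounded below and converge to a compact Riemannian manifold of the same dimension. We conclude by (A6). \qed

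\begin{remark}
Give the three-dimensional Heisenberg group the frame $\partial_x$, $\partial_y+x\partial_z$, and divide it by the translation $y\mapsto y+1/j$. These Sasakian manifolds collapse to the Grushin plane, with frame $\partial_x$, $x\partial_z$. Its tangent cones on the line $x=0$ are not Carnot groups, so the null sets in Theorems \ref{tangent} and \ref{sasaki} cannot be removed. Outside the Sasakian class, a collapsed limit can have non-abelian tangent cones. An example is the product of $\mathbb H$ with a shrinking horizontal circle.
\end{remark}

\begin{remark}
We do not estimate the Hausdorff dimension of the exceptional set in Theorem \ref{tangent}. For collapsed limits that are not Sasakian, we do not know whether the rank $k_1$ is almost everywhere constant.
\end{remark}

\section{Appendix: Riemannian Ricci limit spaces}

We state here the known results used above. A \emph{Ricci limit space} is a pointed measured Gromov--Hausdorff limit of complete $N$-dimensional Riemannian manifolds with $\Ric\ge-\Lambda$ and normalized volume measures. For fixed $N$ and $\Lambda$ this class is compact, and it consists of $\mathrm{RCD}(-\Lambda,N)$ spaces. We write $\Gamma$, $\Delta$ and $P_t$ for the carr\'e du champ, the Laplacian and the heat semigroup.

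Suppose that a convergence of spaces is realized by maps $\iota_j$. Functions $f_j$ converge \emph{weakly} to $f$ if $\int f_j\,(\phi\circ\iota_j)\,d\mm_j\to\int f\phi\,d\mm$ for all continuous $\phi$ with compact support. They converge \emph{strongly in $L^2$} if their $L^2$ norms converge too. The pairing of a strongly convergent sequence with a weakly convergent sequence bounded in $L^2$ converges.

\begin{enumerate}[\rm({A}1)]
\item \emph{Local estimates} \cite{CC3,Ch,AGS,Ji}. The Bishop--Gromov inequality holds. So does the Poincar\'e inequality
\[
\fint_{B(x,r)}\Big|f-\fint_{B(x,r)}f\Big|\le Cr\Big(\fint_{B(x,2r)}\Gamma(f)\Big)^{1/2},
\]
with $C$ depending only on $N$ and an upper bound for $\Lambda r^2$. Each $f\in W^{1,2}$ is Lipschitz on each of countably many Borel sets that cover almost all the space. One has $\mathrm{Lip}(P_tf)\le C(\Lambda,t)\|f\|_\infty$. If $f$ and $\Delta f$ are bounded on $B(x,2r)$, then $f$ is Lipschitz on $B(x,r)$, with a constant depending only on these bounds and on $N,\Lambda,r$.

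\item \emph{Stability} \cite{CC3,GMS,AH}. Consider a convergent sequence of Ricci limit spaces with fixed $N$ and $\Lambda$. If $f_j\to f$ strongly in $L^2$, then $P_tf_j\to P_tf$ strongly in $L^2$. If $f_j$ and $\Delta f_j$ are locally uniformly bounded, a subsequence converges locally uniformly to a function $f$, and $\Delta f_j\to\Delta f$ weakly. For two such sequences, $\Gamma(f_j,f'_j)\to\Gamma(f,f')$ weakly. If the limit is compact, the eigenvalues of $\Delta$ converge.

\item \emph{Essential dimension} \cite{CC3,CN,GP,Ki}. There is an integer $k\le N$ such that almost every tangent cone is $\R^k$. On a set of full measure, $\mm$ is absolutely continuous with respect to the $k$-dimensional Hausdorff measure. The Gram matrix $(\Gamma(f_\alpha,f_\beta))$ of any $k+1$ Sobolev functions is singular almost everywhere. Given a countable dense subset of $W^{1,2}$, at almost every point some $k$ of its elements have an invertible Gram matrix. The integer $k$ is lower semicontinuous under convergence.

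\item \emph{Splitting} \cite{Gi,ABS}. Consider a limit for which the constants $\Lambda$ tend to zero. Suppose that harmonic functions $F_1,\dots,F_k$ on it have a constant positive definite Gram matrix $q$. Then the space splits off a factor $(\R^k,q)$, with projection $F$. If the essential dimension is at most $k$, then $F$ is an isometry.

\item \emph{Second order regularity} \cite{Sa}. If $f,f'$ are bounded Lipschitz functions in the domain of $\Delta$ and $\Delta f,\Delta f'\in W^{1,2}$, then $\Gamma(f,f')\in W^{1,2}$.

\item \emph{Collapse} \cite{Co,CC1}. If the volumes of the unit balls at the base points tend to zero, the limit has Hausdorff dimension at most $N-1$. If they are bounded below, then $k=N$ and the volumes converge to the $N$-dimensional Hausdorff measure, normalized to agree with the volume on manifolds. In that case the limit is a topological $N$-manifold outside a closed set of Hausdorff dimension at most $N-2$. If the limit is a compact smooth Riemannian $N$-manifold, the terms of the sequence are eventually diffeomorphic to it.
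\end{enumerate}

\end{document}
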